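\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\L}{\Lambda}
\newcommand{\Lmin}{\underline{\Lambda}}
\newcommand{\taumin}{\underline{\tau}}
\newcommand{\Xmin}{\underline{X}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\law}{\operatorname{law}}

\title{Minimal solutions of the supercooled Stefan problem\\
are physical: a short proof and a converse}
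\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The freezing front of a supercooled liquid can jump. In the McKean--Vlasov
formulation of the one-dimensional problem, a solution is called physical if
its jumps obey a local selection rule, and minimal if it lies below every other
solution. Cuchiero, Rigger and Svaluto-Ferro proved that the minimal solution
is physical when the initial condition is integrable. This note contains:
(i)~An elementary proof of their theorem, valid for every initial law. It
consists of a comparison with one explicit barrier and an inequality for one
Gaussian increment. (ii)~A short derivation of their propagation of minimality
theorems from the same comparison principle. (iii)~A proof of the converse
theorem, that every physical solution is minimal. Physical solutions are
therefore unique, and propagation of minimality holds without any perturbation
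or assumption on the initial law.
\end{abstract}

\section{Introduction}

\subsection{The supercooled Stefan problem}

Consider a liquid on the half-line whose temperature $u$ is below the freezing
point $0$, and let $[0,\L_t]$ be the region that is frozen at time $t$. For a
constant $\alpha>0$, the classical model reads
\[
\partial_t u=\tfrac12\partial_{xx}u\quad\text{for }x>\L_t,\qquad
u(t,\L_t)=0,\qquad \dot\L_t=-\tfrac{\alpha}{2}\,\partial_xu(t,\L_t).
\]
The speed of the front may become infinite in finite time
\citep{sherman1970}. A global theory must allow $\L$ to jump, and it needs a
rule for the size of the jumps.

\subsection{Probabilistic formulation}

As in \cite{DNS2022}, we work with the McKean--Vlasov problem
\begin{equation}\label{eq:MV}
\left\{\begin{aligned}
X_t&=Z_t-\L_t,\qquad Z_t=X_{0-}+B_t,\\
\tau&=\inf\{t\ge0: X_t\le0\},\\
\L_t&=\alpha\P(\tau\le t).
\end{aligned}\right.
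\end{equation}
Here $X_{0-}$ is any real random variable and $B$ is an independent standard
Brownian motion. The unknown $\L$ belongs to the set $M$ of (weakly) increasing
right-continuous functions $\ell\colon[0,\infty)\to[0,\alpha]$, with the
convention $\ell_{0-}=0$. The associated particle system is
\begin{equation}\label{eq:PS}
\left\{\begin{aligned}
X^{i,N}_t&=Z^i_t+\e_N-\L^N_t,\\
\tau_{i,N}&=\inf\{t\ge0: X^{i,N}_t\le0\},\\
\L^N_t&=\frac{\alpha}{N}\sum_{i=1}^N\ind{\{\tau_{i,N}\le t\}},
\end{aligned}\right.
\end{equation}
where $Z^1,Z^2,\dots$ are independent copies of $Z$ and $\e_N$ is a
deterministic perturbation, possibly zero. It also serves as a model of default
contagion among $N$ banks; see \cite{NS2019} and \cite{HLS2019}.

\subsection{Solution concepts and earlier work}

Problem \eqref{eq:MV} can have several solutions. A solution $\Lmin$ is
\emph{minimal} if $\Lmin\le\L$ for every solution $\L$. We write $\Xmin$ and
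$\taumin$ for the corresponding process and hitting time. A solution is
\emph{physical}, a notion due to \cite{DIRT2015}, if
\begin{equation}\label{eq:phys}
\L_t-\L_{t-}=\alpha\inf\{x>0:\P(\tau\ge t,\ X_{t-}\le\alpha x)<x\},
\qquad t\ge0 .
\end{equation}
One usually assumes $X_{0-}\ge0$ and writes $X_{t-}\in[0,\alpha x]$. This gives
the same condition, because then $X_{t-}\ge0$ on $\{\tau\ge t\}$.

Confirming a conjecture of Delarue, Nadtochiy and Shkolnikov,
\citet[Theorem 6.5]{CRS2023} showed that the minimal solution is physical if
$X_{0-}$ is integrable. Their proof passes through \eqref{eq:PS} with
$\e_N=N^{-\gamma}$. It uses tightness in the Skorokhod $M_1$-topology,
auxiliary optimization problems to identify the limit, and an estimate on
default cascades to carry \eqref{eq:phys} to the limit. The inequality
``$\ge$'' in \eqref{eq:phys} is quoted from \citet[Proposition 1.2]{HLS2019}.

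The work closest to ours is \citet[Section 4]{LS2024}, which treats a more
general model with common noise and uses no particles. There the minimal
solution is obtained from Tarski's fixed point theorem. Its jumps are analyzed
by restarting the equation, and they are identified with the limit of a cascade
set off by a vanishing perturbation. The main results of that paper are stated
for bounded initial densities and require no moments. \cite{BH2026} appeal to
the same argument for initial data of infinite mass.

Whether a physical solution must in turn be minimal is the uniqueness problem
for physical solutions raised in \cite{HLS2019}. Uniqueness was proved under
conditions on the initial density by \cite{DNS2022} and \cite{MS2024}.
\cite{munoz2025} showed that uniqueness for short times implies global
uniqueness, and \cite{BH2026} obtained it for bounded densities when $\Lmin$ is
continuous on some interval $(0,\e)$. To our knowledge the general case has
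remained open. By \cite{baker2023}, it is equivalent for integrable data to the
stability of $\Lmin$ under shifts of $X_{0-}$, which is Conjecture 6.10 of
\cite{CRS2023}.

\subsection{Main results}

Our main purpose is to prove as directly as possible that \emph{the minimal
solution is physical}. We share with \cite{LS2024} the idea of working with the
order structure of the problem. The simplification comes from the fact that
$\Lmin$ lies below every \emph{supersolution}, and that a suitable
supersolution can be written down: follow $\Lmin$ before time $t$, stay at a
constant level for a short while, and then jump to $\alpha$. No auxiliary
equation has to be solved, so we need no restarting, no approximation and no
topology on $M$. The results are as follows.

\begin{itemize}
\item The minimal solution exists and is physical for every initial law
(Theorem~\ref{thm:main}). We prove its existence and both inequalities in
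\eqref{eq:phys} from the definitions.
\item Perturbed propagation of minimality holds, and so does the unperturbed
version if physical solutions are unique (Theorem~\ref{thm:prop}). This
recovers Theorems 6.2 and 6.6 of \cite{CRS2023}, with almost sure convergence.
\item Every physical solution is minimal (Theorem~\ref{thm:converse}). Hence
the uniqueness assumption is always satisfied, and the stability conjecture is
true (Corollary~\ref{cor:full}).
\end{itemize}

Section~\ref{sec:minimal} contains the entire proof of the main theorem and
uses nothing from the later sections. Section~\ref{sec:particles} treats the
particle system, and Section~\ref{sec:converse} the converse.

\section{The minimal solution and its jumps}\label{sec:minimal}

For a solution $\L$ and $t\ge0$, put
\[
G_t(y):=\alpha\P(\tau<t\ \text{ or }\ Z_t\le y),\qquad
b_t:=\inf\{y>\L_{t-}:G_t(y)<y\}.
\]
Thus $G_t(y)$ is the total loss that would result from moving the front to $y$
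at time $t$, and $b_t\le\alpha$. Since $\L_{t-}=\alpha\P(\tau<t)$, the
substitution $y=\L_{t-}+\alpha x$ turns \eqref{eq:phys} into
\begin{equation}\label{eq:phys2}
\L_t=b_t,\qquad t\ge0 .
\end{equation}

\subsection{Comparison with supersolutions}\label{sec:comparison}

In this subsection $Z$ may be any process with continuous paths. Define
\[
\Gamma[\ell]_t:=\alpha\P(Z_s\le\ell_s\text{ for some }s\le t),\qquad \ell\in M.
\]
Up to the factor $\alpha$, this is the distribution function of the first time
at which $Z\le\ell$. So $\Gamma$ maps $M$ to $M$. It preserves the pointwise
order, and its fixed points are the solutions of \eqref{eq:MV}. We call
$\ell\in M$ a \emph{supersolution} if $\Gamma[\ell]\le\ell$. The first lemma is
the argument of \cite{tarski1955}.

\begin{lemma}\label{lem:tarski}
There is a solution $\Lmin$ that lies below every supersolution. In particular,
$\Lmin$ is the minimal solution.
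\end{lemma}

\begin{proof}
The constant $\alpha$ is a supersolution. Let $\Lmin$ be the pointwise infimum
of all supersolutions. It is increasing, and it is right-continuous because
$\inf_{s>t}\inf_\ell\ell_s=\inf_\ell\inf_{s>t}\ell_s$. For every supersolution
$\ell$ we have $\Gamma[\Lmin]\le\Gamma[\ell]\le\ell$, whence
$\Gamma[\Lmin]\le\Lmin$. Applying $\Gamma$ shows that $\Gamma[\Lmin]$ is itself
a supersolution, whence $\Lmin\le\Gamma[\Lmin]$.
\end{proof}

The next lemma introduces the barrier. (Boundaries that are constant for a
short time also appear, as part of an iteration, in Section 2 of
\citealp{DNS2022}.)

\begin{lemma}\label{lem:barrier}
Let $0\le t<u$ and suppose that
\begin{equation}\label{eq:barrier}
\alpha\P\Big(\taumin<t\ \text{ or }\ \min_{[t,u]}Z\le y\Big)\le y .
\end{equation}
Then $\Lmin\le y$ on $[0,u)$.
\end{lemma}

\begin{proof}
By \eqref{eq:barrier} we have $y\ge\Lmin_{t-}$, and we may assume $y\le\alpha$.
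Then
\[
\ell_s:=\begin{cases}
\Lmin_s,& s<t,\\ y,& t\le s<u,\\ \alpha,& s\ge u
\end{cases}
\]
defines an element of $M$. The function $\Gamma[\ell]$ equals $\Lmin$ on
$[0,t)$, is at most $y$ on $[t,u)$ by \eqref{eq:barrier}, and never exceeds
$\alpha$. So $\ell$ is a supersolution, and $\Lmin\le\ell$.
\end{proof}

\subsection{The physical jump condition}

We return to $Z=X_{0-}+B$. The following bound is Proposition 1.2 of
\cite{HLS2019}. As in that paper, we argue by contradicting right-continuity.
A single Gaussian increment suffices for this.

\begin{lemma}\label{lem:lower}
Every solution of \eqref{eq:MV} satisfies $\L_t\ge b_t$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Write $a=\L_t$ and $b=b_t$, and suppose that $a<b$. The function $G_t$ is
increasing, $G_t(a)=a$, and $G_t(y)\ge y$ for $a<y<b$. Hence
$G_t(y)\ge y\wedge b$ for all $y\ge a$.

Choose $h>0$ so small that $m:=\L_{t+h}$ satisfies $m-a<b-m$, and let
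$\xi:=B_t-B_{t+h}$. If $Z_t\le a\vee(m+\xi)$, then $Z_t\le\L_t$ or
$Z_{t+h}\le\L_{t+h}$, so that $\tau\le t+h$. As $\xi$ is independent of
$(Z_s)_{s\le t}$, it follows that
\begin{align*}
m=\alpha\P(\tau\le t+h)
&\ge\E\big[G_t\big(a\vee(m+\xi)\big)\big]
 \ge\E\big[\big(a\vee(m+\xi)\big)\wedge b\big]\\
&=m+\E\big[(\xi-(m-a))^+\big]-\E\big[(\xi-(b-m))^+\big].
\end{align*}
In the last step we used $(a\vee z)\wedge b=z+(a-z)^+-(z-b)^+$ and the symmetry
of $\xi$. Since $c\mapsto\E[(\xi-c)^+]$ is strictly decreasing, the right-hand
side exceeds $m$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
For every $\alpha>0$ and every law of $X_{0-}$, the minimal solution of
\eqref{eq:MV} exists and is physical.
\end{theorem}

\begin{proof}
Let $G_t$ and $b_t$ belong to the solution $\Lmin$ of Lemma~\ref{lem:tarski},
and suppose that $G_t(y)<y$. By continuity of $Z$, the left-hand side of
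\eqref{eq:barrier} decreases to $G_t(y)$ as $u\downarrow t$. So
\eqref{eq:barrier} holds for some $u>t$, and Lemma~\ref{lem:barrier} gives
$\Lmin_t\le y$. Taking the infimum over $y$ yields $\Lmin_t\le b_t$. Together
with Lemma~\ref{lem:lower}, this is \eqref{eq:phys2}.
\end{proof}

\section{Convergence of the particle system}\label{sec:particles}

For fixed $\omega$, system \eqref{eq:PS} is problem \eqref{eq:MV} with $Z$
replaced by a continuous process of law
\[
\eta_N(\omega):=\frac1N\sum_{i=1}^N\delta_{Z^i(\omega)+\e_N}.
\]
Section~\ref{sec:comparison} therefore applies for each $\omega$ and provides
the minimal solution $\Lmin^N$ of \eqref{eq:PS}, with particles
$\Xmin^{i,N}$.\footnote{The process $\Lmin^N$ is adapted, because it is the
$N$-th iterate of $\Gamma$ at $0$, as in \citet[Lemma 3.1]{CRS2023}. Indeed,
the iterates $\ell^k$ increase, stay below $\Lmin^N$ and take values in
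$\frac\alpha N\mathbb Z$. Suppose that $\ell^k\ge\Lmin^N\wedge\frac{k\alpha}N$,
and let $u$ be the first time at which $\ell^{k+1}\ge\frac{(k+1)\alpha}N$.
Before $u$ we have $\ell^{k+1}\le\ell^k$, so $\ell^k$, raised to $\alpha$ from
$u$ on, is a supersolution. This gives
$\ell^{k+1}\ge\Lmin^N\wedge\frac{(k+1)\alpha}N$.}
All we need in addition is a deterministic stability statement.

We write $\ell^N\to\ell$ in $M$ if $\ell^N_t\to\ell_t$ at all continuity points
$t>0$ of $\ell$. By Helly's theorem, every sequence in $M$ has a convergent
subsequence. If the limit solves \eqref{eq:MV}, then $\ell/\alpha$ is a proper
distribution function, so the convergence also holds in the L\'evy metric.
Processes $Z-\ell$ are extended by the value $Z_0$ to $[-1,0)$ and viewed in
$D([-1,\infty))$ with the $M_1$-topology. We use two facts about this topology
on a compact interval \citep[Corollary 12.5.1 and Theorem 12.7.3]{whitt2002}.
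Monotone functions converge if they converge on a dense set containing the
endpoints, and addition is continuous at pairs of paths one of which is
continuous. Consequently,
\begin{equation}\label{eq:M1}
z^N\to z\text{ locally uniformly},\quad\ell^N\to\ell\text{ in }M
\quad\Longrightarrow\quad z^N-\ell^N\to z-\ell\text{ in }D([-1,\infty))
\end{equation}
for continuous paths $z^N,z$.

The next proposition is a variant of \citet[Theorem 6.4]{CRS2023}; see also
\cite{baker2023}. Step 1 is the crossing argument of \cite{DIRT2015}. In
Step 2, Lemma~\ref{lem:barrier} takes the place of the cascade estimate.

\begin{proposition}\label{prop:stability}
Let $\eta_N\to\law(Z)$ weakly on $C([0,\infty))$, and let $\L^N$ be the minimal
solution driven by a process $\zeta^N$ of law $\eta_N$. If $\L^N\to\L$ in $M$,
then $\L$ is a physical solution of \eqref{eq:MV}, and
$\zeta^N-\L^N\to Z-\L$ in law on $D([-1,\infty))$.
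\end{proposition}

\begin{proof}
By Skorokhod's representation theorem we may assume that $\zeta^N\to Z$ locally
uniformly, almost surely. The last assertion then follows from \eqref{eq:M1}.
Let $\tau_N$ and $\tau$ be the first times at which $\zeta^N\le\L^N$ and
$Z\le\L$, respectively. Note that $\tau<\infty$ almost surely.

\medskip
\underline{Step 1:} We show that $\tau_N\to\tau$ almost surely. Suppose that
$\tau_N\to s<\infty$ along a subsequence. For each continuity point $s'>s$ of
$\L$ we get $Z_s=\lim\zeta^N_{\tau_N}\le\lim\L^N_{s'}=\L_{s'}$. Hence
$Z_s\le\L_s$ and $\tau\le s$. On the other hand, by the strong Markov property
there are times $s>\tau$ arbitrarily close to $\tau$ with $Z_s<Z_\tau\le\L_s$.
Since $Z$ is continuous, they can be chosen among the continuity points of
$\L$. Then $\zeta^N_s<\L^N_s$, and thus $\tau_N\le s$, for large $N$.

It follows that $\L^N_t=\alpha\P(\tau_N\le t)\to\alpha\P(\tau\le t)$ for all but
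countably many $t$. So $\L$ is a solution.

\medskip
\underline{Step 2:} We verify \eqref{eq:phys2}. Let $G_t(y)<y$. Put
$r=(t-h)^+$ and $u=t+h$, with $h>0$ so small that the last inequality in
\[
\limsup_{N\to\infty}\alpha\P\Big(\tau_N<r\text{ or }\min_{[r,u]}\zeta^N\le y\Big)
\le\alpha\P\Big(\tau<t\text{ or }\min_{[r,u]}Z\le y\Big)<y
\]
holds. The first inequality follows from Step 1 and the reverse Fatou lemma. By
Lemma~\ref{lem:barrier}, $\L^N\le y$ on $[0,u)$ for large $N$, so $\L_t\le y$.
Thus $\L_t\le b_t$, and Lemma~\ref{lem:lower} gives equality.
\end{proof}

\begin{theorem}[Propagation of minimality]\label{thm:prop}
Assume one of the following:
\begin{enumerate}
\item[(a)] $\e_N=N^{-\gamma}$ with $\gamma\in(0,1/2)$;
\item[(b)] $\e_N\to0$, and \eqref{eq:MV} has only one physical solution.
\end{enumerate}
Then, almost surely, $\Lmin^N\to\Lmin$ in $M$ and
$\frac1N\sum_{i=1}^N\delta_{\Xmin^{i,N}}\to\law(\Xmin)$ weakly on
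$D([-1,\infty))$.
\end{theorem}

\begin{proof}
By the law of large numbers for empirical measures, $\eta_N(\omega)\to\law(Z)$
for almost every $\omega$. For such $\omega$, Proposition~\ref{prop:stability}
shows that every limit point $\L$ of $(\Lmin^N(\omega))$ is a physical
solution, and that both assertions follow once we know $\L=\Lmin$. In case (b)
this holds by Theorem~\ref{thm:main}.

In case (a) we use, as do \cite{CRS2023}, the Dvoretzky--Kiefer--Wolfowitz
inequality \citep{massart1990}. Let $F_N$ be the empirical distribution
function of the first times at which $Z^i\le\Lmin$, for $i\le N$. These times
are independent with distribution function $\Lmin/\alpha$, so
\[
\P\big(\|\alpha F_N-\Lmin\|_\infty>\e_N\big)\le2\exp(-2N\e_N^2/\alpha^2).
\]
By the Borel--Cantelli lemma, almost surely
$\alpha F_N\le\ell^N:=(\Lmin+\e_N)\wedge\alpha$ for large $N$. Since
$Z^i_s+\e_N\le\ell^N_s$ implies $Z^i_s\le\Lmin_s$, the function $\ell^N$ is
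then a supersolution for \eqref{eq:PS}. Hence $\Lmin^N\le\Lmin+\e_N$, which
gives $\L\le\Lmin$. Equality follows from minimality.
\end{proof}

\section{Identification of physical solutions}\label{sec:converse}

We now prove the converse of Theorem~\ref{thm:main}. Replacing $X_{0-}$ by its
positive part changes neither $\Gamma$ nor \eqref{eq:phys}, so we may assume
$X_{0-}\ge0$ for this purpose. Let $\L$ be any solution and
$J:=\{t\ge0:\L_t>\L_{t-}\}$. Every continuous path starting in $[0,\infty)$
satisfies
\begin{equation}\label{eq:position}
Z_s\ge\L_{s-}\quad\text{for }s\le\tau,\qquad
Z_\tau\le\L_\tau\quad\text{if }\tau<\infty.
\end{equation}
Define
\[
U_t(y):=y-\alpha\P(Z_{t\wedge\tau}\le y),\qquad t,y\ge0 .
\]
By \eqref{eq:position}, $U_t(y)=y-G_t(y)$ for $y>\L_{t-}$. Therefore
\begin{equation}\label{eq:sign}
U_t\le0\ \text{ on }(\L_{t-},\L_t)\quad\text{if $\L$ is physical.}
\end{equation}

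Passing to $U$ amounts to integrating the Stefan problem once in space, which
is a classical device. Formally, $U$ solves the heat equation with $U=0$ and
$\partial_yU=1$ on the front. Its flux through the front is thus $1/2$,
whichever solution we consider. The next two lemmas make this precise without
any regularity of $\L$. The resulting identity is a relative of the Laplace
transform identity of \cite{BH2026}, who also exploit the sign of the jump
terms. The new point is a test function that does not see the jumps of $\Lmin$.

Let $\P_x$ be the law on path space under which $Z$ is a Brownian motion
started at $x$, regard $\tau$ as a functional of the path, and set
\[
\Q:=\int_0^\infty U_0(x)\,\P_x\,\dd x .
\]
As $|U_0(x)|\le x+\alpha$, this is a finite signed measure on each set
$\{\min_{[0,T]}Z\le R\}$, and we use it only on such sets. Since
$U_0(x)=x-\alpha\P(X_{0-}\le x)$, the measure $\Q$ is the same for all
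solutions. The first lemma rests on time reversal, in the spirit of the duality
of \cite{siegmund1976}.

\begin{lemma}\label{lem:dual}
For every solution and every $t\ge0$,
\[
\Q(\tau\ge t,\ Z_t\in\dd y)=U_t(y)\ind{\{y>\L_{t-}\}}\,\dd y .
\]
\end{lemma}

\begin{proof}
For $t=0$ this is the definition of $\Q$. Let $t>0$. By \eqref{eq:position},
the left-hand side vanishes on $(-\infty,\L_{t-}]$. Fix $y>\L_{t-}$ and let
$Y_s:=y+B_s-B_t$, $s\le t$, be the translate of $Z$ that ends at $y$.

Let $H$ be the event that $Y_s\le\L_s$ for some $s<t$. Since $Y$ is continuous,
$\L$ is increasing and $y>\L_{t-}$, on $H$ there is a last such time
$\sigma<t$, and $Y_\sigma=\L_\sigma$. Put $\sigma:=0$ on $H^c$. The event
$K:=\{\tau<t\text{ or }Z_t\le y\}$ satisfies
\[
K=\{\tau\le\sigma\}\ \text{ on }H,\qquad K=\{X_{0-}\le Y_0\}\ \text{ on }H^c .
\]
Indeed, $Z-Y$ is constant in time, so in each case the event on the right
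implies $K$. If that event fails, then $\tau>\sigma$ and $Z_\sigma>Y_\sigma$.
Hence $Z>Y>\L$ on $(\sigma,t)$ and $Z_t>y$, so $K$ fails.

The reversed process $(Y_{t-r})_{r\le t}$ is a Brownian motion started at $y$,
independent of $X_{0-}$, and $t-\sigma$ is a bounded stopping time for it. In
particular $\E[Y_\sigma]=y$. Let $\mathcal G$ be the $\sigma$-field of the
reversed process at this stopping time; it contains $H$. By the strong Markov
property, given $\mathcal G$, the process
$(B_{\sigma-r}-B_\sigma)_{r\le\sigma}$ is a Brownian motion run for time
$\sigma$ and independent of $X_{0-}$. The same is then true of its reversal
$(B_s)_{s\le\sigma}$. Because $\L$ is a solution, we obtain
\[
\alpha\P(K\mid\mathcal G)=\L_\sigma=Y_\sigma\ \text{ on }H,\qquad
\alpha\P(K\mid\mathcal G)=Y_\sigma-U_0(Y_0)\ \text{ on }H^c .
\]
Taking expectations gives
\[
U_t(y)=y-\alpha\P(K)
=\E\big[U_0(y-B_t);\ y-B_t+B_s>\L_s\text{ for all }s<t\big].
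\]
To conclude, integrate over a bounded Borel subset of $(\L_{t-},\infty)$ and
substitute $x=y-B_t$ under the expectation.
\end{proof}

In particular, since $\{\tau=s\}=\{\tau\ge s,\ Z_s\le\L_s\}$,
\begin{equation}\label{eq:jumpmass}
\Q(\tau=s,\ Z_s\in\dd y)=U_s(y)\ind{\{\L_{s-}<y<\L_s\}}\,\dd y .
\end{equation}

\begin{lemma}\label{lem:flux}
For every solution and every $t>0$, we have $\Q(\tau<t,\ \tau\notin J)=t/2$.
\end{lemma}

\begin{proof}
\underline{Step 1:} We compute $\Q(\tau<t)$. For $R>\alpha$, the definition of
$\Q$ and Lemma~\ref{lem:dual} give, respectively,
\begin{align*}
\Q(Z_t\le R)&=\tfrac12\E\big[((R-B_t)^+)^2\big]-\alpha\E\big[(R-Z_t)^+\big],\\
\Q(\tau\ge t,\ Z_t\le R)&=\tfrac12R^2-\alpha\E\big[(R-Z_{t\wedge\tau})^+\big]
-\int_0^{\L_{t-}}U_t(y)\,\dd y .
\end{align*}
Subtract and let $R\to\infty$. We have $\E[((R-B_t)^+)^2]-R^2\to t$. The
difference $(R-Z_{t\wedge\tau})^+-(R-Z_t)^+$ is dominated by
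$|B_t-B_{t\wedge\tau}|$ and converges to $B_t-B_{t\wedge\tau}$, which has mean
zero. Hence
\begin{equation}\label{eq:total}
\Q(\tau<t)=\frac t2+\int_0^{\L_{t-}}U_t(y)\,\dd y .
\end{equation}

\underline{Step 2:} We show that the integral is the contribution of the jumps.
For $0<y<\L_{t-}$ let $s:=\inf\{r:\L_r>y\}$, so that $s<t$ and
$\L_{s-}\le y\le\L_s$. The variables $Z_{s\wedge\tau}$ and $Z_{t\wedge\tau}$
agree on $\{\tau\le s\}$. On $\{\tau>s\}$ both exceed $y$, because $Z_s>\L_s$
and $Z_{t\wedge\tau}\ge\L_{(t\wedge\tau)-}>y$. Thus $U_t(y)=U_s(y)$. If
$s\notin J$, then $y=\L_s$ and $U_s(y)=\L_s-\alpha\P(\tau\le s)=0$. Using
\eqref{eq:jumpmass}, we find that the integral in \eqref{eq:total} equals
\[
\sum_{s\in J,\ s<t}\int_{\L_{s-}}^{\L_s}U_s(y)\,\dd y=\Q(\tau<t,\ \tau\in J).
\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:converse}
For every $\alpha>0$ and every law of $X_{0-}$, the minimal solution is the
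only physical solution of \eqref{eq:MV}.
\end{theorem}

\begin{proof}
Let $\L$ be physical and fix $T>0$. Denote the set of jump times of $\Lmin$ by
$\underline J$. For a Brownian motion started from $y$ at time $s$, let
$\varphi(s,y)$ be the probability that the first time at which it is at or
below $\Lmin$ lies in $[s,T)\setminus\underline J$.

As $\Lmin\le\L$, we have $\tau\le\taumin$ on every path. Lemma~\ref{lem:flux}
for $\Lmin$ and the strong Markov property under each $\P_x$ give
\[
\frac T2=\Q(\taumin<T,\ \taumin\notin\underline J)
=\int_{\{\tau<T\}}\varphi(\tau,Z_\tau)\,\dd\Q .
\]
On $\{\tau\notin J\}$ we have $Z_\tau=\L_\tau$ by \eqref{eq:position}. So
Lemma~\ref{lem:flux} for $\L$, together with \eqref{eq:jumpmass}, turns this
into
\[
\frac T2=\frac12\int_0^T\varphi(s,\L_s)\,\dd s
+\sum_{s\in J,\ s<T}\int_{\L_{s-}}^{\L_s}\varphi(s,y)\,U_s(y)\,\dd y .
\]
Since $0\le\varphi\le1$ and the sum is nonpositive by \eqref{eq:sign}, it
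follows that $\varphi(s,\L_s)=1$ for almost every $s<T$.

However, $\Lmin$ is bounded and right-continuous. A Brownian motion started
strictly above $\Lmin_s$ at time $s$ therefore stays above $\Lmin$ on $[s,T]$
with positive probability. That is, $\varphi(s,y)<1$ for $y>\Lmin_s$. Hence
$\L_s=\Lmin_s$ for almost every $s<T$. As both functions are right-continuous
and $T$ was arbitrary, $\L=\Lmin$.
\end{proof}

\begin{corollary}\label{cor:full}
The conclusion of Theorem~\ref{thm:prop} holds for every initial law and every
sequence $\e_N\to0$, in particular for $\e_N=0$. Moreover, the map
$\law(X_{0-})\mapsto\Lmin$ is continuous from the weak topology to $M$. In
particular, Conjecture 6.10 of \cite{CRS2023} holds.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:converse}, case (b) of Theorem~\ref{thm:prop} applies. If
$X^N_{0-}\to X_{0-}$ in law, apply Proposition~\ref{prop:stability} to Brownian
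motions $\zeta^N$ started from $X^N_{0-}$. Every limit point of the
corresponding minimal solutions is physical, and hence equal to $\Lmin$.
\end{proof}

\end{document}
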